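# Capacity-Achieving List-Recoverable Codes with Fully Polynomial Decoding Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** In list recovery, a decoder receives $\ell$ candidate symbols for each of the $n$ positions of a code. It must find every codeword that uses a candidate in all but a $\rho$ fraction of the positions. A random code of rate $R$ tolerates $\rho=1-R-\epsilon$ with only $O(\ell/\epsilon)$ such codewords, over an alphabet of size polynomial in $\ell$. The codes known to have efficient decoders are designed for small $\ell$: as $\ell$ grows, either the rate vanishes, or the alphabet size or decoding time becomes superpolynomial.

We remove this restriction. For all $n,\ell,R,\epsilon$ we give a Monte-Carlo construction of a code of rate $R$, over an alphabet of size $(2\ell)^{\mathrm{poly}(1/\epsilon)}$, that is list recoverable from a $1-R-\epsilon$ fraction of errors with output list size $2\ell/\epsilon$. The decoder is deterministic, is correct on all inputs simultaneously, and runs in time $n\ell^2\cdot\mathrm{poly}(\log(n\ell),1/\epsilon)$. For $\ell=1$ this gives list decoding at capacity with constant alphabet, list size $2/\epsilon$, and time $n\cdot\mathrm{poly}(\log n,1/\epsilon)$.

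We build on the prefix search that Cheraghchi and Nakos introduced for group testing, and apply it to the intermediate values of an erasure decoder.

## 1 Introduction

List recovery arose as a step in the decoding of concatenated and expander-based codes [GI01]. For each position $i$ of a codeword, one knows a set $S_i$ of at most $\ell$ symbols. The true symbol belongs to $S_i$ except at $\rho n$ unknown positions, and the task is to list all codewords consistent with this information. The case $\ell=1$ is list decoding.

The notion has since been used for expanders and condensers [GUV09], group testing [INR10, NPR11], and heavy hitters [LNNT16, DW22]; see the survey [RV25]. In these applications $\ell$ is the size of an expanding set or the number of defective or heavy items. It is often much larger than $n$, so the dependence on $\ell$ matters most.

**Capacity.** A random code of rate $R$ over an alphabet of size $(2\ell)^{O(1/\epsilon)}$ is list recoverable at radius $1-R-\epsilon$ with output list size $O(\ell/\epsilon)$ (see [RV25]). The radius $1-R$ cannot be exceeded with short lists. For $\ell\ge2$ and large $n$, the output list size at radius $1-R-\epsilon$ must be at least $(1-R)\ell/\epsilon-2$ [GST22]; see also [BCPZ26]. Linear codes are far from this bound, since they need lists of size $\ell^{\Omega(R/\epsilon)}$ [CZ25, LS25].

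**Work on efficient list recovery.** Folded Reed–Solomon codes reach capacity [GR08], and their analysis has been sharpened repeatedly [GW13, KRSW23, BCDZ26]. Constant alphabets can be obtained from algebraic geometry [GX12, GR22] or from expanders [ST25, GGH26]. Very recently, Brakensiek et al. [BCC+26] gave explicit nonlinear subcodes of folded Reed–Solomon codes with output list size $\mathrm{poly}(\ell/\epsilon)$. Their symbols consist of order $\ell/\epsilon^2$ field elements, and their decoder runs in time $O_{R,\ell,\epsilon}(1)\cdot n^{O(1)}$. Parvaresh–Vardy codes [PV05, GUV09] do handle large $\ell$ in polynomial time, but their rate tends to zero as $\ell$ grows.

**Large input lists.** Doron and Wootters [DW22] pointed out that the known efficient constructions are not efficient in $\ell$. They asked for codes of constant rate, with alphabet size $\mathrm{poly}(\ell)$ and output list size $O(\ell)$, whose decoding time depends well, ideally linearly, on $\ell$. They solved a relaxation in which the encoder is randomized, decoding may fail, and the lists come from a union of codewords. For worst-case lists, to our knowledge, even decoding time $\mathrm{poly}(n,\ell)$ was open, for explicit and Monte-Carlo constructions alike.

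**Our Contributions.** We obtain decoding time polynomial in all parameters, and we do so at capacity.

- *With errors*
  1. Codes of every rate $R$ that are list recoverable at radius $1-R-\epsilon$, for every $\ell$. They have alphabet size $(2\ell)^{\mathrm{poly}(1/\epsilon)}$, output list size $2\ell/\epsilon$, and decoding time $n\ell^2\,\mathrm{poly}(\log(n\ell),1/\epsilon)$.
  2. As a special case, list decoding at capacity over a constant alphabet, with list size $2/\epsilon$ and time $n\,\mathrm{poly}(\log n,1/\epsilon)$.
- *Without errors*

  3. For every fixed $\eta>0$, codes of constant rate with alphabet size $O(\ell^2)$, output list size $O(\ell)$, and decoding time $\ell^{1+\eta}\,\mathrm{poly}(n\log\ell)$.

The constructions are Monte-Carlo rather than explicit. They also do not reach the ideal running time $O(n\ell)$.

## 2 Preliminaries

### 2.1 Notation

Logarithms are in base two, and $[n]=\{1,\dots,n\}$. We write $\|$ for concatenation and $\oplus$ for bitwise XOR. The alphabet is $\Sigma=\{0,1\}^W$, so a codeword has $N=nW$ bits. The notation $\widetilde O(f)$ means $f\cdot(\log(\ell N)/\epsilon)^{O(1)}$, with an absolute constant in the exponent. Algorithms run on a RAM, and sampling procedures may draw uniform integers from any range.

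### 2.2 Catalan Numbers and Hashing

**Lemma 2.1.** *The infinite $\ell$-ary tree has at most $(e\ell)^M$ subtrees consisting of the root and $M$ further nodes.*

*Proof.* The count is the generalized Catalan number $\frac1{M+1}\binom{\ell(M+1)}{M}$. This is at most $\ell^M(M+1)^M/M!=\ell^M\prod_{i=1}^M(1+1/i)^i\le(e\ell)^M$. ∎

A random function is *$\kappa$-wise independent* if its values at any $\kappa$ or fewer distinct points are independent and uniform.

**Lemma 2.2.** *A $\kappa$-wise independent function between strings of fixed lengths at most $u$ can be sampled in time $\kappa u\,\mathrm{polylog}(\kappa u)$. It can be evaluated on a batch of $O(\kappa)$ points within the same bound.*

For this, take a random polynomial of degree less than $\kappa$ over $\mathbb F_2[X]/(X^{2\cdot3^i}+X^{3^i}+1)$, where $i$ is least with $2\cdot3^i\ge u$. Pad the inputs, truncate the outputs, and use fast multipoint evaluation [vzGG13, Corollary 10.8].

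### 2.3 List-Recoverable Codes

An *instance* is a tuple $S=(S_1,\dots,S_n)$ of nonempty subsets of $\Sigma$, each of size at most $\ell$. Nonemptiness is no restriction, since enlarging a list only adds solutions. Writing each list as a sequence of $\ell$ symbols, with repetitions allowed, shows that

$$\text{there are at most } 2^{\ell N}\text{ instances.}\tag{1}$$

A word $y$ is *$\rho$-close* to a tuple of lists if $y_i$ is missing from the $i$th list for at most a $\rho$ fraction of the positions $i$.

**Definition 2.3.** A code of rate $k/N$ is an injective map $C:\{0,1\}^k\to\Sigma^n$. It is *$(\rho,\ell,L)$-list recoverable* if, for every instance $S$, at most $L$ messages have an encoding that is $\rho$-close to $S$. It is list recoverable *in time $T$* if a deterministic algorithm finds exactly these messages in time $T$.

A *Monte-Carlo construction* samples the description of a code once. With the stated probability, the code and its decoder are then correct on all instances, including instances chosen with full knowledge of the description.

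## 3 Results

Our main tool is a code whose decoder returns a slightly oversized list of candidates.

**Theorem 3.1.** *There is an absolute constant $c$ with the following property. Let $n\ge2$, $\ell\ge1$ and $R,\epsilon>0$ satisfy $R+\epsilon<1$, and let $W\ge(2/\epsilon)^c\log(2\ell)$. In time $\widetilde O(\ell N)$ one can sample:*

- *an injective map $E:\{0,1\}^{k'}\to\Sigma^n$ with $k'\ge(R+0.95\epsilon)N$, computable in time $\widetilde O(\ell N)$;*
- *a deterministic decoder that runs in time $\widetilde O(\ell^2N)$ and outputs at most $\Lambda^*$ strings, where $\Lambda^*=\widetilde O(\ell)$ and $\log\Lambda^*\le\epsilon N/20$.*

*With probability at least $1-n^{-20}$, for every instance $S$ the output contains every $z$ such that $E(z)$ is $(1-R-\epsilon)$-close to $S$.*

### 3.1 List Recovery at Capacity

**Theorem 3.2 (Main theorem).** *Under the hypotheses of Theorem 3.1, there is a Monte-Carlo construction of a code of rate at least $R$ that, with probability at least $1-n^{-10}$, is $(1-R-\epsilon,\ \ell,\ 2\ell/\epsilon)$-list recoverable in time $\widetilde O(\ell^2N)$. Sampling and encoding take time $\widetilde O(\ell N)$.*

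No relation between $n$, $\ell$ and $\epsilon$ is assumed. For fixed $R$, the output list size is optimal up to a constant factor. No linear code can be decoded within this time bound in general, because its output alone may have size $\ell^{\Omega(R/\epsilon)}$.

The table compares constructions at constant rate $R$ and radius $1-R-\epsilon$, for $\ell\ge2$.

| Code | Bits per symbol | Output list | Decoding time | Explicit |
|---|---|---|---|---|
| Random | $O(\epsilon^{-1}\log\ell)$ | $O(\ell/\epsilon)$ | exponential | no |
| Folded RS [GR08] | $O(\epsilon^{-2}\log\ell\log\frac n\epsilon)$ | $(n/\epsilon)^{O(\epsilon^{-2}\log\ell)}$ | $(n/\epsilon)^{O(\epsilon^{-2}\log\ell)}$ | yes |
| Folded RS [GW13, BCDZ26] | $O(\ell\epsilon^{-2}\log\frac{n\ell}\epsilon)$ | $\ell^{O(1/\epsilon)}$ | at least $\ell^{\Omega(1/\epsilon)}$ | yes |
| Expander-based [ST25] | $\exp(\mathrm{poly}(\ell/\epsilon))$ | $O_{\ell,\epsilon}(1)$ | $O_{\ell,\epsilon}(n\,\mathrm{polylog}\,n)$ | yes |
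| Folded RS subcodes [BCC+26] | $O(\ell\epsilon^{-2}\log\frac{n\ell}\epsilon)$ | $\mathrm{poly}(\ell/\epsilon)$ | $O_{\ell,\epsilon}(1)\,n^{O(1)}$ | yes |
| **Theorem 3.2** | $\mathrm{poly}(1/\epsilon)\log\ell$ | $2\ell/\epsilon$ | $\widetilde O(n\ell^2)$ | no |

### 3.2 List Decoding

Taking $\ell=1$ and $W=\lceil(2/\epsilon)^c\rceil$ gives the following.

**Corollary 3.3.** *There is a Monte-Carlo construction of codes of rate $R$, over an alphabet of size $2^{\mathrm{poly}(1/\epsilon)}$, that are list decodable at radius $1-R-\epsilon$ with list size $2/\epsilon$. Sampling, encoding and deterministic decoding take time $n\,\mathrm{poly}(\log n,1/\epsilon)$.*

The Monte-Carlo codes of Guruswami and Xing [GX12] already have list size $O(1/\epsilon)$, and a smaller alphabet, but their decoding time is not polynomial in $1/\epsilon$. Guo and Ron-Zewi [GR22] raised the question of combining constant alphabet, constant list size and time $\mathrm{poly}(n,1/\epsilon)$. Their explicit codes need time $\exp(\mathrm{poly}(1/\epsilon))\,\mathrm{poly}(n)$ to output the list. Corollary 3.3 achieves all three properties with a Monte-Carlo construction.

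### 3.3 List Recovery without Errors

**Theorem 3.4.** *Let $0<\epsilon<1$ and $n\ge1000/\epsilon^2$. Let $a$ be an integer with $\epsilon W<a\le(1-\epsilon)W-\log\ell-2$. There is a Monte-Carlo construction of a code of rate at least $a/W-\epsilon$ that, with probability $1-2^{-\Omega(\ell N)}$, is $(0,\ell,2\ell/\epsilon)$-list recoverable in time $\ell\cdot\min\{2^a,\ell\}\cdot\mathrm{poly}(N)$.*

The largest allowed $a$ gives rate at least $1-(\log\ell+3)/W-2\epsilon$, close to the zero-error capacity $1-(\log\ell)/W$.

For the third contribution, fix $\eta\le1/2$, let $\ell$ be large, and take $W=\lceil2\log\ell\rceil$, $a=\lfloor\eta\log\ell\rfloor$ and $\epsilon=\eta/8$. The rate is then at least $\eta/4$, and the time is $\ell^{1+\eta}\,\mathrm{poly}(n\log\ell)$.

## 4 Overview of Techniques and Comparison with Previous Work

Cheraghchi and Nakos [CN20] find defective items by growing their prefixes. Each prefix is hashed to a bucket, and it is extended only if that bucket tests positive. The total number of surviving prefixes is bounded by a union bound over the possible shapes of the search. The resulting failure probability is small enough for a second union bound, over all inputs. Price and Scarlett [PS20] found essentially the same algorithm independently.

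When there are no errors, this idea carries over to codes almost unchanged. The $i$th symbol contains a hash of the first $i$ chunks of the message, and $S_i$ plays the role of the positive buckets. That is Theorem 3.4.

Errors break this search. If the true symbol may be missing from $S_i$, then every extension has to be kept, and a burst of errors makes the search exponential. We deal with this in three steps.

**Searching over the values of an erasure decoder.** A missing symbol is an erasure at an unknown position. Take an erasure code whose decoder repeatedly computes one value from at most two known ones. Run this decoder on lists, applying every rule to every pair of candidates. The true values are then derived without any knowledge of where the erasures are.

To remove false values, each symbol carries a short hash of every intermediate value. The hashes that occur in the input lists define positive buckets, and a derived candidate survives only if it falls in one. A long run of the decoder has a short description but requires many hash coincidences, so it is unlikely.

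**Halving the length.** The hashes fit into a symbol only if the erasure code is short. We therefore use many short blocks and scatter their symbols at random. One such level turns lists for $m$ positions into lists for $\lceil m/2\rceil$ positions, with symbols about twice as long and a small fraction of errors. The longer symbols allow smaller losses in rate at later levels, so the losses are summable. In the end one position remains, and a small fraction of one position means no error.

**Charging every level to the original input.** If each level multiplied the list size by even a constant, we would lose a power of $n$. However, all lists at all levels are determined by the $\ell N$ bits of the instance. We take each union bound over the original instances, which keeps the list size $\widetilde O(\ell)$ throughout.

**Borrowed ingredients.**

- The short erasure code is Arıkan's polar code [Ari09]. Lemma 5.1 is a known type of estimate [AT09, GX15], which we prove because we need it uniformly in the erasure probability.
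- Scattering the symbols of short blocks is due to Alon, Edmonds and Luby [AEL95].
- Recursions on the length appear in [Spi96] for codes and in [NPR11] for group testing.
- Pseudorandom subcodes were used to shorten output lists in [GW13], and to prune prefixes during decoding in [GX12]. Lemma 7.1 is an argument of this kind. In those works an algebraic decoder first finds a subspace of candidates. Here the hashing drives the entire search, which is what permits large $\ell$.

## 5 Construction of the Code

### 5.1 The Polar Network

For $D$ a power of two we define a network $\mathcal N_D$. Its variables hold strings of a common length, and it has $D$ *inputs* and $D$ *outputs*.

The network $\mathcal N_1$ has one variable, which is both its input and its output. For $D\ge2$, take two copies $\mathcal N'$ and $\mathcal N''$ of $\mathcal N_{D/2}$, with outputs $v'_i$ and $v''_i$. The inputs of $\mathcal N_D$ are those of $\mathcal N'$ followed by those of $\mathcal N''$. Its outputs are the new variables

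$$x_i=v'_i\oplus v''_i,\qquad x_{i+D/2}=v''_i\qquad(i\in[D/2]).$$

Each equation gives *rules*, which compute any one of its variables from the remaining one or two. We call the latter the *premises* of the rule. There are $D(\log D+1)$ variables and $\frac52D\log D$ rules. The inputs determine all variables, and the outputs determine the inputs.

Given $I\subseteq[D]$, we *freeze* the inputs outside $I$ to zero. A set $F\subseteq[D]$ is *harmless* if the rules reach every variable when started from the frozen inputs and the outputs $x_i$ with $i\notin F$. Otherwise $F$ is *harmful*. Subsets of harmless sets are harmless. If $I\neq\emptyset$, then $[D]$ is harmful, because the frozen inputs do not determine the others.

**Lemma 5.1.** *Let $\gamma\le1/200$ be a power of $1/2$, let $D=\gamma^{-62}$, and let $p\in[0,1]$ be a multiple of $\gamma$. In time $\mathrm{poly}(D)$ one can find $I\subseteq[D]$ with $|I|\ge(1-p-\gamma)D$ such that the following holds. If $F$ contains each element of $[D]$ independently with probability $p$, then $F$ is harmful with probability at most $2^{-1/\gamma^2}$.*

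*Proof.* Put $Z^{(1)}_1(p)=p$. For $i\le D/2$, put

$$Z^{(D)}_i(p)=Z^{(D/2)}_i(2p-p^2),\qquad Z^{(D)}_{i+D/2}(p)=Z^{(D/2)}_i(p^2).$$

We first show by induction that, for any $D$, $I$ and $p$, the set $F$ is harmful with probability at most $\sum_{i\in I}Z^{(D)}_i(p)$. This is clear for $D=1$.

For $D\ge2$, let $F'$ consist of the $i\le D/2$ for which at least one of $i,i+D/2$ lies in $F$. Let $F''$ consist of those for which both do. These sets have product distributions with parameters $2p-p^2$ and $p^2$. Suppose that $F'$ is harmless in $\mathcal N'$ and $F''$ is harmless in $\mathcal N''$. The rules reach $v'_i$ for $i\notin F'$, and hence all of $\mathcal N'$. They then reach $v''_i$ for $i\notin F''$, hence all of $\mathcal N''$, and finally all outputs. A union bound completes the induction.

Write $\gamma=2^{-g}$. For uniform $i$, the number $Z_i^{(D)}(p)$ is distributed as $Y_{62g}$, where $Y_0=p$ and $Y_{t+1}$ equals $Y_t^2$ or $2Y_t-Y_t^2$ with equal probability. This process is a martingale.

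Let $\phi(y)=\sqrt{y(1-y)}$. By Cauchy–Schwarz,

$$\phi(y^2)+\phi(2y-y^2)=\phi(y)\left(\sqrt{y(1+y)}+\sqrt{(1-y)(2-y)}\right)\le\sqrt3\,\phi(y).$$

Since $(\sqrt3/2)^5\le1/2$, we get $\mathbb E\,\phi(Y_{50g})\le\gamma^{10}$. With $\zeta=\gamma^{13}$, Markov's inequality gives

$$\mathbb P[\zeta<Y_{50g}<1-\zeta]\le\frac{\gamma^{10}}{\sqrt{\zeta/2}}\le\gamma^2,\qquad \mathbb P[Y_{50g}\ge1-\zeta]\le\frac p{1-\zeta}\le p+2\zeta.$$

Suppose that $Y_{50g}\le\zeta$, and consider $Q_t=\log(1/Y_t)-(62g-t)$. We have $Q_{50g}\ge g\ge1$. A squaring step at least doubles $Q_t$. The other step at most doubles $Y_t$, so it does not decrease $Q_t$.

By Hoeffding's inequality, the last $12g$ steps contain at least $3g$ squarings, except with probability $e^{-1.5g}\le\gamma^2$. In that case $Y_{62g}\le2^{-1/\gamma^3}$.

Take $I=\{i:Z^{(D)}_i(p)\le2^{-1/\gamma^3}\}$. Then $|I|/D\ge1-p-2\zeta-2\gamma^2\ge1-p-\gamma$, and the sum over $I$ is at most $D\,2^{-1/\gamma^3}\le2^{-1/\gamma^2}$. The numbers $Z^{(D)}_i(p)$ are dyadic rationals with $O(gD)$ bits, so $I$ can be computed exactly. ∎

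### 5.2 One Level

A level produces $m\ge2$ symbols of $w$ bits each. Its other parameters are an error fraction $\rho$ and an accuracy $\gamma\le1/200$, which is a power of $1/2$. Put $D=\gamma^{-62}$ and $\Lambda=\ell D^6$. We require

$$0\le\rho\le1-10\gamma,\qquad w\ge D^5\log(2\ell).\tag{2}$$

Round $\rho$ up to a multiple $p$ of $\gamma$, and take $I$ from Lemma 5.1. Then $K=|I|\ge(1-\rho-2\gamma)D>0$. Define

$$m'=\lceil m/2\rceil,\quad d=\lceil m'D/m\rceil,\quad s=\lfloor w/d\rfloor,\quad\tau=\lfloor w/D^4\rfloor,\quad b=s-D^2\tau,\quad w'=Kb.$$

The level encodes $m'$ symbols of $w'$ bits, which we call *blocks*. Each of the $m$ output symbols is divided into $d$ *slots* of $s$ bits. A slot has room for one $b$-bit *piece* and $D^2$ *tags* of $\tau$ bits.

We use $\mathcal N_D$ on $b$-bit strings, with unfrozen inputs $u_1,\dots,u_K$. We add *prefix variables* $P_1,\dots,P_K$, with the rules $P_1\leftarrow u_1$ and $P_t\leftarrow P_{t-1}\|u_t$. Let $V$ be the resulting set of variables. There are at most $D^2$ variables and at most $D^2$ rules.

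Splitting a string $z\in\{0,1\}^{w'}$ into $u_1,\dots,u_K$ gives each $v\in V$ a value $v(z)$. These values satisfy all rules, and $P_K(z)=z$.

The level makes the following independent random choices:

- a uniformly random injection $\pi$ from $[m']\times[D]$ to the $md$ slots;
- for each $\beta\in[m']$ and $v\in V$, a $\Lambda$-wise independent function $h_{\beta,v}$ from strings of the length of $v$ to $\{0,1\}^\tau$.

> **Algorithm 1: encoding $(z_1,\dots,z_{m'})$ at one level**
>
> 1. For each block $\beta$, compute the tag vector $\sigma_\beta=\big(h_{\beta,v}(v(z_\beta))\big)_{v\in V}$.
> 2. For each $\beta$ and each $i\in[D]$, write $(x_i(z_\beta),\sigma_\beta)$ into slot $\pi(\beta,i)$.
> 3. Set all unused bits to zero.

This map is injective, since the outputs of the network determine its inputs.

**Lemma 5.2.** *We have $(1-\rho-5\gamma)mw\le m'w'\le mw$ and $\tau\ge w/(2D^4)\ge8\log(D\Lambda)$.*

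*Proof.* For the upper bound, $m'w'\le m'Ds\le mds\le mw$. For the lower bound we use three estimates.

- Since $md\le m'D+m\le(1+\gamma)m'D$, we have $m'D\ge(1-\gamma)md$.
- Since $d\le D$, condition (2) gives $s\ge(1-\gamma)w/d\ge w/(2D)$.
- Hence $D^2\tau\le w/D^2\le\gamma s$, so $b\ge(1-\gamma)s$.

Together these give $m'Kb\ge(1-\rho-2\gamma)(1-\gamma)^3mw\ge(1-\rho-5\gamma)mw$. Finally, by (2),

$$\tau\ge\frac w{2D^4}\ge\frac D2\log(2\ell)\ge8(7\log D+\log\ell)=8\log(D\Lambda).\qquad∎$$

### 5.3 Stacking the Levels

Let $J=\lceil\log n\rceil$ and $n_j=\lceil n/2^j\rceil$. Then $n_j=\lceil n_{j-1}/2\rceil$ and $n_J=1$. For $j\in[J]$, let $\gamma_j$ be the largest power of $1/2$ not exceeding $\epsilon/(200j^2)$. Put

$$\rho_0=1-R-\epsilon,\qquad\rho_j=\gamma_j\ \ (j\ge1),\qquad W_0=W.$$

Level $j$ is sampled independently, with parameters $(m,w,\rho,\gamma)=(n_{j-1},W_{j-1},\rho_{j-1},\gamma_j)$. We write $E_j$ for its encoder, and $W_j,D_j,\Lambda_j,\tau_j$ for its values of $w',D,\Lambda,\tau$. We also put $N_j=n_jW_j$. Note that $\ell\le\Lambda_1\le\dots\le\Lambda_J$.

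The code of Theorem 3.1 is $E=E_1\circ\cdots\circ E_J$, with $k'=N_J$.

**Lemma 5.3.** *If $c$ is large enough, then every level satisfies (2), and $(R+0.95\epsilon)N\le N_j\le N$ for $0\le j\le J$.*

*Proof.* The first condition in (2) is immediate, as is the claim about $N_0$. Suppose the lemma holds below $j$. Since $2^{j-1}\le n$, we have $n_{j-1}\le4n/2^j$. Also $N_{j-1}\ge\epsilon N/2$. Therefore

$$W_{j-1}\ge\epsilon2^jW/8,\qquad\text{while}\qquad D_j^5\le(400j^2/\epsilon)^{310}.$$

The ratio $j^{620}/2^j$ is bounded, so a single absolute constant $c$ gives (2) for every $j$. Lemma 5.2 applied to levels $1,\dots,j$ now gives $N_j\le N$ and

$$\frac{N_j}N\ge R+\epsilon-5\gamma_1-\sum_{i=2}^j(\gamma_{i-1}+5\gamma_i)\ge R+\epsilon-\frac{6\epsilon}{200}\sum_{i\ge1}\frac1{i^2}\ge R+0.95\epsilon.\qquad∎$$

## 6 Decoding Algorithm Analysis and Proof of Theorem 3.1

The decoder of a level receives $m$ lists, possibly empty, each of size at most $\Lambda$. For a block $\beta$ and $i\in[D]$, take the list at the position containing slot $\pi(\beta,i)$. Let $A_i$ be the set of contents of that slot over all symbols in the list. The decoder runs the following procedure on every block, breaking ties in a fixed way.

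> **Algorithm 2: decoding block $\beta$ from $A_1,\dots,A_D$**
>
> 1. For each $v\in V$, let $T_v$ be the set of $v$-tags occurring in $A_1\cup\dots\cup A_D$. These are the *positive buckets* of $v$.
> 2. Create an ordered list $L_v$ for each $v\in V$. For an output $x_i$, it holds the pieces occurring in $A_i$. For a frozen input, it holds zero. All other lists are empty.
> 3. While some list $L_v$ has an unprocessed entry $a$:
>    - Mark $a$ as processed.
>    - Apply each rule having $v$ as a premise to $a$, paired with every current entry of the other premise's list if there is one.
>    - For each resulting value $a'$ of a variable $v'$, *insert* $a'$ at the end of $L_{v'}$ if $a'\notin L_{v'}$ and $h_{\beta,v'}(a')\in T_{v'}$.
>    - At the $\Lambda$th insertion, *abort* and return $\emptyset$.
> 4. Return $L_{P_K}$.

At all times $|T_v|\le D\Lambda$ and $|L_v|\le2\Lambda$. The returned list has fewer than $\Lambda$ entries.

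The full decoder starts from $S^{(0)}=S$. For $j=1,\dots,J$, it decodes level $j$ on $S^{(j-1)}$ to obtain a tuple $S^{(j)}$ of $n_j$ lists. It outputs the single list in $S^{(J)}$.

We first show that the true value of a block is found when its erasures are harmless.

**Lemma 6.1.** *Let $z\in\{0,1\}^{w'}$ have tag vector $\sigma$ in block $\beta$. Suppose that $F=\{i:(x_i(z),\sigma)\notin A_i\}$ is harmless. If Algorithm 2 does not abort, then its output contains $z$.*

*Proof.* Since $F\ne[D]$, some $A_i$ contains the true tag vector. Hence $h_{\beta,v}(v(z))\in T_v$ for all $v$.

Suppose the true values of the premises of a rule belong to their lists at the end of the run. When the last of them was processed, the rule produced the true value of its conclusion. That value passes the hash test, so it also belongs to its list.

The true values of the frozen inputs and of the outputs outside $F$ are present initially. As $F$ is harmless, induction gives $v(z)\in L_v$ for all variables of $\mathcal N_D$, and then for $P_1,\dots,P_K$. ∎

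The next lemma is our version of the trajectory count of [CN20].

**Lemma 6.2.** *Fix $A_1,\dots,A_D$, each of size at most $\Lambda$. Over the choice of $(h_{\beta,v})_{v\in V}$, Algorithm 2 aborts with probability at most $2^{-\tau\Lambda/2}$.*

*Proof.* Describe an insertion by the rule used and the indices of its premises in their lists. Call a sequence of $\Lambda$ such descriptions a *trajectory*. There are at most $(D^2(2\Lambda)^2)^\Lambda$ trajectories.

The initial lists and the sets $T_v$ are fixed. We can therefore replay a trajectory without looking at the hash functions: at each step, apply the named rule to the named entries and append the result to its list. Discard the trajectory if an index is out of range or a result is already present. Each remaining trajectory determines $\Lambda$ distinct pairs $(v_t,a_t)$, consisting of a variable and a value.

If the algorithm aborts, then its insertions form one of the remaining trajectories, and $h_{\beta,v_t}(a_t)\in T_{v_t}$ for every $t$. For a fixed trajectory these $\Lambda$ events are independent, and each has probability at most $D\Lambda2^{-\tau}$. The probability of aborting is thus at most

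$$\left(4D^3\Lambda^32^{-\tau}\right)^\Lambda\le\left((D\Lambda)^42^{-\tau}\right)^\Lambda\le2^{-\tau\Lambda/2},$$

where the last step uses Lemma 5.2. ∎

An adversary who knows the hash functions may be able to make a particular block abort. An instance has too few bits to make many blocks abort.

**Lemma 6.3.** *Fix $j\in[J]$. With probability at least $1-2^{-\ell N}$, on every instance at most $\gamma_jn_j/2$ blocks of level $j$ abort.*

*Proof.* Condition on levels $1,\dots,j-1$ and on the injection of level $j$. An instance now determines the sets $A_i$ of every block of level $j$. The hash functions of these blocks are independent of each other and of the conditioning.

Fix an instance. By Lemma 6.2 and a union bound over sets of blocks, more than $\gamma_jn_j/2$ blocks abort with probability at most $2^{n_j-\gamma_jn_j\tau_j\Lambda_j/4}$. By Lemmas 5.2 and 5.3,

$$n_j\tau_j\ge\frac{n_{j-1}}2\cdot\frac{W_{j-1}}{2D_j^4}\ge\frac{\epsilon N}{8D_j^4}.$$

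Using $\Lambda_j=\ell D_j^6$, $\epsilon\ge200\gamma_j$ and $D_j\ge1/\gamma_j$, we get

$$\frac{\gamma_jn_j\tau_j\Lambda_j}4\ge\frac{\gamma_j\epsilon D_j^2}{32}\,\ell N\ge3\ell N.$$

So the probability for a fixed instance is at most $2^{-2\ell N}$. A union bound using (1) finishes the proof. ∎

It remains to show that few blocks receive harmful erasures. At a given level, for $B\subseteq[m]$, let $F_\beta(B)$ be the set of $i\in[D]$ such that slot $\pi(\beta,i)$ lies in a position of $B$.

**Lemma 6.4.** *With probability at least $1-2^{-m'/(4\gamma)}$ over $\pi$, the following holds. For every $B\subseteq[m]$ with $|B|\le\rho m$, the set $F_\beta(B)$ is harmful for at most $\gamma m'/2$ blocks $\beta$.*

*Proof.* Add dummy elements to $[m']\times[D]$ to obtain a set $U$ of size $md$. Regard $\pi$ as the restriction of a uniformly random bijection from $U$ to the slots.

Call $X\subseteq U$ *bad* if $\{i:(\beta,i)\in X\}$ is harmful for more than $\gamma m'/2$ blocks $\beta$. Supersets of bad sets are bad. Hence the probability $f(t)$ that a uniform $t$-element subset of $U$ is bad is nondecreasing in $t$.

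Let $X$ contain each element of $U$ independently with probability $p$. By the standard bound on the median of a binomial distribution, $|X|\ge\lfloor pmd\rfloor$ with probability at least $1/2$. The blocks are independent under this distribution, so Lemma 5.1 gives

$$\tfrac12f(\lfloor pmd\rfloor)\le\mathbb P[X\text{ is bad}]\le2^{m'}\left(2^{-1/\gamma^2}\right)^{\gamma m'/2}=2^{m'-m'/(2\gamma)}.$$

For fixed $B$, the elements mapped into positions of $B$ form a uniform subset of size $|B|d\le\lfloor pmd\rfloor$. There are at most $2^m\le2^{2m'}$ choices of $B$. The failure probability is therefore at most $2^{1+3m'-m'/(2\gamma)}\le2^{-m'/(4\gamma)}$. ∎

**Proof of Theorem 3.1.** The map $E$ is injective, and the bound on $k'$ is Lemma 5.3.

*Failure probability.* We have $\log n\le j+\log n_j\le jn_j$, so $n_j/(4\gamma_j)\ge50j^2n_j\ge50\log n$. Also $\ell N\ge50\log n$. Hence the conclusions of Lemmas 6.3 and 6.4 hold at every level, except with probability $2Jn^{-50}\le n^{-20}$. Assume that they do.

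*Correctness.* Let $E(z)$ be $\rho_0$-close to an instance $S$. Put $y^{(J)}=z$ and $y^{(j-1)}=E_j(y^{(j)})$. We claim that $y^{(j)}$ is $\rho_j$-close to $S^{(j)}$ for all $j$. This holds for $j=0$.

Suppose it holds for $j-1$, and let $B$ be the set of positions where $y^{(j-1)}$ is missing from $S^{(j-1)}$. For $z=y^{(j)}_\beta$, the set $F$ of Lemma 6.1 is contained in $F_\beta(B)$. So $y^{(j)}_\beta\in S^{(j)}_\beta$ unless block $\beta$ aborts or $F_\beta(B)$ is harmful. Each exception affects at most $\gamma_jn_j/2$ blocks, which proves the claim.

At $j=J$ there is one position and $\rho_J<1$. Hence the output contains the original string $z$.

*Output size.* Take $\Lambda^*=\Lambda_J=\ell D_J^6$. Every $D_j$ is polynomial in $\log(2n)/\epsilon$, so $\Lambda^*=\widetilde O(\ell)$. By (2), $N\ge W_{J-1}\ge D_J^5\log(2\ell)$. It follows that $\epsilon N/20\ge D_J^4\log(2\ell)\ge\log\Lambda^*$.

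*Running time.* Consider one level. All values have $O(w)$ bits, because $w'\le2w$. Algorithm 2 processes at most $3D\Lambda$ entries. Each entry produces at most $D^2$ batches of at most $2\Lambda$ values. We hash each batch by Lemma 2.2, and test membership in $T_v$ and $L_v$ with balanced search trees.

A block thus costs $\widetilde O(\ell^2w)$, and a level costs $\widetilde O(\ell^2mw)\le\widetilde O(\ell^2N)$. Sampling and encoding involve at most $D^2$ hash functions per block, and cost $\widetilde O(\ell N)$ per level. There are $\lceil\log n\rceil$ levels. ∎

## 7 Obtaining the Optimal Output List Size

One more hash, of the entire message, removes the surplus candidates.

**Lemma 7.1.** *Let $\epsilon N\ge20$ and $t=\lceil3\epsilon N/4\rceil<k'$. Suppose each instance $S$ is assigned a fixed set $\Gamma(S)\subseteq\{0,1\}^{k'}$ of size at most $2^{\epsilon N/20}$. Let $r=\lfloor2\ell/\epsilon\rfloor+1$, and let $H:\{0,1\}^{k'-t}\to\{0,1\}^t$ be $r$-wise independent. With probability at least $1-2^{-0.4\ell N}$, every $\Gamma(S)$ contains at most $2\ell/\epsilon$ strings of the form $x\|H(x)$.*

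*Proof.* Distinct strings of this form have distinct first parts. So any $r$ fixed distinct strings all have this form with probability at most $2^{-tr}$. By (1), the failure probability is at most

$$2^{\ell N}\left(2^{\epsilon N/20-t}\right)^r\le2^{\ell N-0.7\epsilon Nr}\le2^{-0.4\ell N}.\qquad∎$$

**Proof of Theorem 3.2.** Sample $E$ and its decoder by Theorem 3.1, and let $\Gamma(S)$ be the decoder's output on $S$. Independently sample $H$ as in Lemma 7.1, and set $C(x)=E(x\|H(x))$. Since $t\le0.8\epsilon N$, the rate is at least $R$. The conclusions of Theorem 3.1 and Lemma 7.1 both hold except with probability $n^{-20}+2^{-0.4\ell N}\le n^{-10}$.

To decode, compute $\Gamma(S)$ and keep the strings of the form $x\|H(x)$. There are at most $2\ell/\epsilon$ of them, and they include every solution. Re-encode each one, and return $x$ if $C(x)$ is $(1-R-\epsilon)$-close to $S$. These steps make $\widetilde O(\ell)$ evaluations, each of cost $\widetilde O(\ell N)$. ∎

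## 8 List Recovery without Errors (Proof of Theorem 3.4)

Let $M=\lceil2\ell n/\epsilon\rceil$. For each $i\in[n]$, independently choose an $M$-wise independent function $h_i:\{0,1\}^{ai}\to\{0,1\}^{W-a}$. Split $z\in\{0,1\}^{an}$ into $a$-bit chunks $z_1,\dots,z_n$, and set

$$E(z)_i=\big(z_i,\ h_i(z_1\|\cdots\|z_i)\big).$$

Fix an instance $S$. The sequences in $S_1\times\dots\times S_i$, for $0\le i\le n$, form a tree of arity at most $\ell$. Call a node *valid* if it is a prefix of some $E(z)$. The valid nodes form a subtree containing the root. If there are at least $M$ valid non-root nodes, then some rooted subtree with exactly $M$ non-root nodes is entirely valid.

Fix such a subtree. Each of its non-root nodes prescribes one value of one function $h_i$. Two distinct nodes with the same sequence of chunks cannot both be valid. If there is no such pair, all $M$ prescriptions hold with probability $2^{-(W-a)M}$. By Lemma 2.1 and (1), some instance has $M$ valid non-root nodes with probability at most

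$$2^{\ell N}\left(e\ell\,2^{a-W}\right)^M\le2^{\ell N-\epsilon WM}\le2^{-\ell N}.$$

Assume this does not happen. The decoder finds all valid nodes by breadth-first search. To extend a valid node of depth $i-1$, it tries each chunk occurring in $S_i$, evaluates $h_i$, and looks up the resulting symbol in $S_i$. There are at most $\min\{2^a,\ell\}$ such chunks. Batching the evaluations at each depth by Lemma 2.2 gives total time $\ell\cdot\min\{2^a,\ell\}\cdot\mathrm{poly}(N)$.

Let $\Gamma(S)$ be the set of strings $z$ obtained at depth $n$. Since $n\ge1000/\epsilon^2$ and $\log\ell\le W$,

$$|\Gamma(S)|<M,\qquad\log M\le W\big(1+\log(3n/\epsilon)\big)\le\epsilon N/20.$$

Apply Lemma 7.1 with $k'=an$, and set $C(x)=E(x\|H(x))$. The rate is at least $a/W-\epsilon$. The decoder evaluates $H$ in batches and returns the at most $2\ell/\epsilon$ messages $x$ with $x\|H(x)\in\Gamma(S)$. ∎

## 9 Conclusion and Future Work

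Hashing the intermediate values of an erasure decoder turns it into a list recovery algorithm. The resulting codes have the rate, radius and output list size of random codes, up to a constant factor in the list size, and their decoding time is polynomial in $n$, $\ell$ and $1/\epsilon$.

Three questions remain.

1. **Linear time in $\ell$.** The factor $\ell^2$ comes from trying all pairs of premises. Can constant rate and a constant fraction of errors be combined with time $\widetilde O(n\ell)$?
2. **Alphabet size.** Random codes need only $O(\epsilon^{-1}\log(2\ell))$ bits per symbol. Our power of $1/\epsilon$ is large, and we have not tried to optimize it.
3. **Explicitness.** The main obstacle is to find hash functions that satisfy Lemma 6.3 deterministically.
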